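\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\bbR}{\mathbb R}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbE}{\mathbb E}
\newcommand{\bbW}{\mathbb W}
\newcommand{\calC}{\mathcal C}
\newcommand{\calD}{\mathcal D}
\newcommand{\calE}{\mathcal E}
\newcommand{\calF}{\mathcal F}
\newcommand{\calK}{\mathcal K}
\newcommand{\calL}{\mathcal L}
\newcommand{\calN}{\mathcal N}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\bv}{\mathbf v}
\newcommand{\bg}{\mathbf g}
\newcommand{\one}{\mathbf 1}

\begin{document}

\title[Entire Solutions of KPP Equations]{Classification of Entire Solutions of Inhomogeneous Fisher-KPP Reaction-Diffusion Equations}
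\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find all entire solutions of Fisher-KPP equations in general inhomogeneous one-dimensional media, with no periodicity, ergodicity, or smallness assumption. They are parametrized homeomorphically by finite measures on two explicit intervals of generalized eigenvalues of the linearization at zero, and the time evolution is linear in these coordinates. In any dimension, we show that entire solutions are in one-to-one correspondence with a convex cone of generalized solutions of the linearization. The proofs rest on an estimate for the time that the Feynman-Kac paths of an entire solution spend near its reaction zone.
\end{abstract}

\maketitle

\section{Introduction and Main Results}

We show that every entire solution of a spatially inhomogeneous Fisher-KPP equation comes from a unique solution of its linearization at $u=0$, provided that the latter is allowed to be infinite in a suitable sense. This holds in any dimension. In one dimension it leads to a complete list of entire solutions.

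Consider the equation
\begin{equation}\label{1.1}
u_t=\Delta u+f(x,u),\qquad f(x,u)=[a(x)-k(x,u)]\,u,
\end{equation}
on $\bbR\times\bbR^d$. We assume throughout that $f$ and $a$ are Lipschitz, that
\begin{equation}\label{1.2}
0<a_-\equiv\inf a\le\sup a\equiv a_+<\infty,\qquad f(x,1)=0,\qquad \inf_x f(x,u)>0\ \text{ for } u\in(0,1),
\end{equation}
and that for some $K,\gamma>0$,
\begin{equation}\label{1.3}
k \text{ is non-decreasing in } u\in[0,1]\qquad\text{and}\qquad 0\le k(x,u)\le Ku^\gamma .
\end{equation}
The basic example is $f(x,u)=a(x)u(1-u)$, but $f$ need not be concave. Let $\calE$ be the set of {\it entire} (defined for all $t\in\bbR$) solutions with $0\le u<1$, with the topology of locally uniform convergence. The only other entire solution with values in $[0,1]$ is $u\equiv1$. The linearization of \eqref{1.1} at zero is
\begin{equation}\label{1.4}
v_t=\calL v\equiv\Delta v+a(x)v,
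\end{equation}
and we let $\la_0\ge a_-$ be the supremum of the spectrum of $\calL$ on $L^2(\bbR^d)$.

When $f$ does not depend on $x$, the set $\calE$ contains the traveling fronts of \cite{F,KPP}. Hamel and Nadirashvili \cite{HN1,HN2} constructed an infinite-dimensional family of mixtures of these fronts and conjectured that it is dense in $\calE$. This was very recently proved for concave $f\in C^2$ by Guo, Wang, and Zhou \cite{GWZ}. They also showed that $\calE$ then has the structure of a convex cone, and represented its critical elements by measures on the sphere. Their proof uses the translation invariance of the equation in space.

Much less is known in inhomogeneous media, even for $d=1$. Most work concerns {\it transition fronts} \cite{BH}. A right-moving one is an entire solution with $u(t,-\infty)=1$ and $u(t,\infty)=0$ such that the sets $\{x\,|\,\eps\le u(t,x)\le1-\eps\}$ have diameters bounded in $t$, for each $\eps>0$. Nolen, Roquejoffre, Ryzhik, and Zlato\v s \cite{NRRZ} discovered that a compactly supported inhomogeneity with $\la_0>2a_-$ can destroy all of them. On the other hand, Zlato\v s \cite{Z} proved that they exist whenever $\la_0<2a_-$. For $\la>\la_0$, let $\phi^\pm_\la>0$ be the unique solutions of
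\[
\calL\phi_\la^\pm=\la\phi_\la^\pm,\qquad \phi^\pm_\la(0)=1,\qquad \lim_{x\to\mp\infty}\phi^\pm_\la(x)=0
\]
(they grow exponentially as $x\to\pm\infty$). It is shown in \cite{Z} that the solutions $e^{\la t}\phi_\la^\pm(x)$ of \eqref{1.4} with $\la\in(\la_0,2a_-)$, and suitable superpositions of them, generate entire solutions of \eqref{1.1}. Existence of a front with maximal decay was left open there. Nadin \cite{N} then constructed {\it critical waves} in general one-dimensional media, as limits of solutions with step-like data. More is known about fronts in periodic \cite{HR} and almost periodic \cite{LXZZ,NR} media, while in random media the width of solutions may be unbounded \cite{CDS}.

These results construct particular solutions, or describe those of a prescribed form. We ask instead what {\it all} the entire solutions are, and exactly which solutions of \eqref{1.4} generate one.

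Ordinary solutions of \eqref{1.4} cannot suffice. The slowest front for $f=u(1-u)$ has the tail $(x-2t)e^{-(x-2t)}$, and it lies below no positive entire solution of \eqref{1.4}. We therefore extend the notion of a solution. Let $\bbW_x$ be the law of (and the expectation for) the Brownian motion $X\in C([0,\infty);\bbR^d)$ with generator $\Delta$ and $X_0=x$, and let $\calF_\tau$ be the canonical filtration. Given $z=(t,x)$, we write $Z_\tau\equiv(t-\tau,X_\tau)$, so that paths run into the past. A {\it generalized solution} of \eqref{1.4} is a measurable family $M=(M_z)_{z\in\bbR^{1+d}}$ of $\sigma$-finite measures on paths such that
\begin{equation}\label{1.5}
\int F(X)\,G(X_{\tau+\cdot})\,dM_z=\bbW_x\Big[F(X)\,e^{\int_0^\tau a(X_s)ds}\int G\,dM_{Z_\tau}\Big]
\end{equation}
for all $\tau\ge0$ and measurable $F,G\ge0$, with $F$ being $\calF_\tau$-measurable. If the total mass $|M|(z)$ of $M_z$ is finite, then $|M|$ is a non-negative entire solution of \eqref{1.4}. By the Feynman-Kac formula, each such solution is the mass of exactly one $M$.

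For a bounded Borel function $V(t,x)\ge0$, let
\[
A_V\equiv\int_0^\infty V(Z_\tau)\,d\tau\qquad\text{and}\qquad M[V](z)\equiv\int e^{-A_V}dM_z .
\]
If $v=M[V]$ is finite, it solves $v_t=\calL v-Vv$. We call $M$ {\it admissible} if there are such $V$ and $\eps>0$ for which $v=M[V]$ is finite, $V=0$ on $\{v<\eps\}$, and
\begin{equation}\label{1.6}
\lim_{\tau\to\infty}v(Z_\tau)=0\quad\text{and}\quad\int_0^\infty v(Z_\tau)^\beta d\tau<\infty\ \text{ for all }\beta>0,\qquad M\text{-a.e.}
\end{equation}
Here ``$M$-a.e.'' means $M_z$-a.e.\ for each $z$. The set $\calK$ of admissible $M$ depends only on $a$. Finally, let $k_u(t,x)\equiv k(x,u(t,x))$ and $A_u\equiv A_{k_u}$.

\begin{theorem}\label{T.1.1}
Assume \eqref{1.2}, \eqref{1.3}, and let $d\ge1$.

(i) For each $M\in\calK$ there is a unique $u=u_M\in\calE$ such that
\begin{equation}\label{1.7}
A_u<\infty\quad M\text{-a.e.}\qquad\text{and}\qquad u=M[k_u].
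\end{equation}
The map $M\mapsto u_M$ is a bijection from $\calK$ onto $\calE$ and commutes with time shifts.

(ii) The set $\calK$ is a convex cone, and it contains each generalized solution lying below one of its elements. We have $u_M\le u_{M'}$ if and only if $M\le M'$, and $u_{M+M'}\le u_M+u_{M'}$.
\end{theorem}

{\it Remarks.} 1. In particular, there is a canonical bijection between the entire solutions for any two reactions with the same $a$, and it preserves order and time shifts.
\smallskip

2. If $M\in\calK$ has finite mass $v$, then the proof shows that $u_M$ is the limit of the solutions of \eqref{1.1} which equal $\min\{v,1\}$ at the times $-n$.
\smallskip

In one dimension we can determine $\calK$. Define
\begin{equation}\label{1.8}
\la_*^\pm\equiv\sup\Big\{\la>\la_0\ \Big|\ \limsup_{x\to\pm\infty}\frac{\ln\phi^\pm_\la(x)-\la\,\partial_\la\ln\phi^\pm_\la(x)}{|x|}<0\Big\},
\end{equation}
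with $\la_*^\pm\equiv\la_0$ if the set is empty.

\begin{theorem}\label{T.1.2}
Assume \eqref{1.2}, \eqref{1.3}, and let $d=1$. Then $\la_*^\pm<\infty$. There are non-zero $M^\sigma\in\calK$, indexed by the points $\sigma=(\la,\pm)$ of
\[
\Sigma\equiv\big([\la_0,\la_*^-]\times\{-\}\big)\cup\big([\la_0,\la_*^+]\times\{+\}\big),
\]
where the two points $(\la_0,\pm)$ may be identified, such that the following hold.

(i) The map $\mu\mapsto u_\mu\equiv u_{\int M^\sigma d\mu(\sigma)}$ is a homeomorphism from the finite non-negative Borel measures on $\Sigma$, with the weak topology, onto $\calE$. We have $u_\mu\le u_{\mu'}$ if and only if $\mu\le\mu'$, and
\begin{equation}\label{1.9}
u_\mu(t+s,x)=u_{e^{\la s}\mu}(t,x).
\end{equation}

(ii) If $\la\in(\la_0,\la_*^\pm)$, then $|M^{(\la,\pm)}|$ is a multiple of $e^{\la t}\phi^\pm_\la(x)$. If $\min\{\la_*^-,\la_*^+\}>\la_0$, then this also holds for $\la=\la_0$, with $\phi^\pm_{\la_0}\equiv\lim_{\la\downarrow\la_0}\phi^\pm_\la$, and the points $(\la_0,\pm)$ are identified precisely when $\phi^+_{\la_0}=\phi^-_{\la_0}$.

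(iii) Let $w_n^\pm$ solve \eqref{1.1} with $w_n^\pm(-n,x)=\one_{\{\pm x>y_n^\pm\}}$, where $y_n^\pm$ is such that $w_n^\pm(0,0)=\frac12$. Then $w_n^\pm$ converges to a time shift of $u_\mu$ with $\mu=\delta_{(\la_*^\pm,\pm)}$.
\end{theorem}

{\it Remarks.} 1. Thus each entire solution is a unique non-linear superposition of pure ones. The fronts from \cite{Z} belong to two one-parameter families of pure solutions. These families extend exactly up to $\la_*^\pm$, where they end at the critical waves from \cite{N}.
\smallskip

2. If $|x|^{-1}\ln\phi_\la^\pm(x)\to\rho(\la)$ as $x\to\pm\infty$, as happens in almost periodic and stationary ergodic media, then $\la_*^\pm$ is the point of $[\la_0,\infty)$ where the speed $\la/\rho(\la)$ is smallest. If $a-a_-$ is compactly supported, then $\la_*^\pm=\max\{\la_0,2a_-\}$.
\smallskip

3. The theorem also covers media in which no transition fronts exist. It yields a dichotomy: $\calE$ is infinite-dimensional if $\max\{\la_*^-,\la_*^+\}>\la_0$, and it is a half-line or a quadrant otherwise.
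\smallskip

4. When $\min\{\la_*^-,\la_*^+\}=\la_0$, we have no explicit criterion for the identification of the points $(\la_0,\pm)$. For $d\ge2$ we do not know whether each element of $\calK$ is an integral of extremal ones.
\smallskip

Our last result answers the question about maximal decay fronts from \cite{Z} for \eqref{1.1}. It includes the borderline value $\la=2a_-$ as well as $\la=\la_*^-$, beyond which the family does not continue.

\begin{theorem}\label{T.1.3}
In the setting of Theorem \ref{T.1.2}, assume that $\la_0<2a_-$. Then $\la_*^\pm\ge2a_-$, and $u_{\delta_{(\la,-)}}$ is a right-moving transition front for each $\la\in(\la_0,\la_*^-]$.
\end{theorem}

Several of our tools come from elsewhere. Changes of measure and killing barriers are standard in the study of traveling fronts via branching processes \cite{Ky}, and they are used in \cite{AM,BGKM} to reduce non-linear uniqueness questions to linear ones. Infinite path measures like our $M_z$ appear in the theory of Brownian penalization \cite{NRY}. The observation that extremal solutions of autonomous linear equations are exponential in time goes back to \cite{KT,Pi}. The difficulty in a general medium is that neither the location of the reaction zone nor the behavior of paths near it can be computed. We replace such computations by two arguments which need no information about the medium. The first is Lemma \ref{L.2.2}, which shows that paths are repelled from the reaction zone. The second is Lemma \ref{L.3.4}, which shows that the growth rate of a pure solution is a convex function of its slope.

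We prove Theorem \ref{T.1.1} in Section \ref{S2} and the other two theorems in Section \ref{S3}. Two auxiliary lemmas are proved in the Appendix.

\section{The Key Lemma and the Proof of Theorem \ref{T.1.1}}\label{S2}

We write $u^s(t,x)\equiv u(t+s,x)$. Constants $C,c>0$ may change from line to line and never depend on $u\in\calE$. The following bounds are proved in the Appendix.

\begin{lemma}\label{L.2.1}
Let $0\not\equiv u\in\calE$.

(i) We have $u(t+s,y)\le Cu(t,x)$ when $|s|,|x-y|\le1$, and $|\nabla u|\le Cu$.

(ii) For each $\theta<1$ there are $C,\kappa>0$ such that $u(t,x)\le\theta$ implies $u(t-s,x)\le Ce^{-\kappa s}u(t,x)$ for all $s\ge0$. In particular, $u(-\infty,x)=0$ and $u(\infty,x)=1$.

(iii) The function $u$ is strictly increasing in $t$.
\end{lemma}

If $v>0$ is an entire solution of $v_t=\calL v-Vv$, let $\bbP^v_z$ be the probability measure whose density on $\calF_\tau$ with respect to $\bbW_x$ is
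\[
e^{\int_0^\tau(a-V)(Z_s)ds}\,v(Z_\tau)/v(z).
\]
Under it, $dX_\tau=2\nabla\ln v(Z_\tau)d\tau+\sqrt2\,dB_\tau$ with $B$ a standard Brownian motion. If $v=M[V]$, then \eqref{1.5} gives
\begin{equation}\label{2.1}
e^{-A_V}M_z=v(z)\,\bbP_z^v .
\end{equation}

Each non-zero $u\in\calE$ solves such an equation with $V=k_u$, and the drift of $\bbP^u_z$ is bounded by a constant $b$ independent of $u$. If also $U\in\calE$ and $R\equiv U/u$, then It\^o's formula shows that
\begin{equation}\label{2.2}
R(Z_\tau)+\int_0^\tau[(k_u-k_U)R](Z_s)\,ds\quad\text{is a local martingale under }\bbP^u_z .
\end{equation}
Since $k_u\ge k_U$ where $R\le1$, the process $\min\{R(Z_\tau),1\}$ is a supermartingale. Hence
\begin{equation}\label{2.3}
\bbP_z^u\big(U(Z_\tau)\ge\rho\,u(Z_\tau)\text{ for some }\tau\big)\le\frac{U(z)}{\rho\,u(z)}\qquad\text{for }\rho\in(0,1].
\end{equation}

Here is our main estimate.

\begin{lemma}\label{L.2.2}
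For each $\theta<1$ and $\beta>0$ there is $C$ such that if $u\in\calE$ and $0<u(z)\le\theta$, then
\[
\bbE^u_z\sum_{j\ge0}\ \sup_{\tau\in[j,j+1]}u(Z_\tau)^\beta\le C .
\]
\end{lemma}

\begin{proof}
We may assume $z=(0,x_0)$, and we drop $u,z$ from $\bbP$ and $\bbE$. We first bound the time spent where $u$ is close to 1. We then show that the density of $X_j$ changes slowly in $j$, which transfers this bound to the region where $u$ is small.

{\it Step 1.} Choose $0<\theta_0<\theta_1<1$ so that $k(x,u)\le a_-/4$ for $u\le\theta_0$ and $k(x,u)\ge a_-/2$ for $u\ge\theta_1$. Apply \eqref{2.2} with $U=u^{-n}\le u$ and sum over $n$. Lemma \ref{L.2.1}(ii) gives
\[
\bbE\int_0^\infty\sum_{n\ge1}\Big[(k_u-k_{u^{-n}})\frac{u^{-n}}u\Big](Z_\tau)\,d\tau\le\sum_{n\ge1}\frac{u^{-n}(z)}{u(z)}\le C .
\]
At a point where $u\ge\theta_1$, consider the first $n$ with $u^{-n}\le\theta_0$. Then $u^{-n}\ge c$ by Lemma \ref{L.2.1}(i), so the $n$-th term is at least $c$. The expected time spent in $\{u\ge\theta_1\}$ is therefore bounded. The elements of $\calE$ are uniformly equicontinuous and the drift is bounded, so with $\theta_2\equiv(1+\theta_1)/2$ we obtain
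\begin{equation}\label{2.4}
\sum_{j\ge1}\bbP\big(u(Z_j)\ge\theta_2\big)\le C .
\end{equation}

{\it Step 2.} Let $h_j(x)\equiv u(-j,x)/u(z)$. Let $\Gamma_j(x,y)$ be the fundamental solution of $\partial_t-\calL+k_u$ from $(-j-1,y)$ to $(-j,x)$, so that $h_j=\Gamma_jh_{j+1}$. If $G_t$ is the heat kernel, then $0\le k\le a$ and Lemma \ref{L.2.1}(iii) yield
\begin{equation}\label{2.5}
G_1(x-y)\le\Gamma_{j}(x,y)\le\Gamma_{j+1}(x,y)\le e^{a_+}G_1(x-y).
\end{equation}
Let $q_1\equiv\Gamma_0(x_0,\cdot)$ and $q_{j+1}\equiv q_j\Gamma_j$. Then $X_j$ has density $p_j\equiv q_jh_j$. For $j\ge2$ put $\alpha_j\equiv h_{j-1}/h_j$ and $\nu_j\equiv q_{j-1}/q_j$. By \eqref{2.5},
\begin{align*}
\bbE[\alpha_{j+1}(X_{j+1})\,|\,X_j]&=\frac{\Gamma_jh_j}{h_j}(X_j)\ge\alpha_j(X_j),\\
\bbE[\nu_j(X_j)\,|\,X_{j+1}]&=\frac{q_{j-1}\Gamma_j}{q_{j+1}}(X_{j+1})\ge\nu_{j+1}(X_{j+1}).
\end{align*}
We have $\alpha_j\le C$ by Lemma \ref{L.2.1}(i). Also $\nu_2\le e^{a_+}2^{d/2}$, and the second inequality extends this bound to all $\nu_j$. If $\xi,\xi'\ge0$ are bounded and $\bbE[\xi'|\xi]\ge\xi$, then $\bbE(\xi'-\xi)^2\le\bbE\xi'^2-\bbE\xi^2$. So the expected squared increments of $\alpha_j(X_j)$ and of $\nu_j(X_j)$ have bounded sums. The uniformly bounded functions
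\[
y_j\equiv1-\alpha_j\nu_j=(p_j-p_{j-1})/p_j
\]
therefore satisfy
\begin{equation}\label{2.6}
\sum_{j\ge2}\bbE\,[y_{j+1}(X_{j+1})-y_j(X_j)]^2\le C .
\end{equation}

Let $\delta_j\equiv y_{j+1}-y_j$. For each $x$ we have
\[
\delta_j(x)^2\le C\int_{|x'-x|\le1}\big([y_j(x)-y_{j+2}(x')]^2+[y_{j+1}(x)-y_{j+2}(x')]^2\big)\,dx'.
\]
The one-step and two-step transition densities of the chain $(X_j)$ are at least $c$ at distances up to 1, by \eqref{2.5} and Lemma \ref{L.2.1}(i). Since also $p_j\le Cp_{j+1}$, it follows from \eqref{2.6} that $\sum_j\int p_j\delta_j^2\,dx\le C$. Summation by parts gives
\[
\sum_{j=2}^Jp_jy_j^4=\sum_{j=2}^J(p_j-p_{j-1})y_j^3=p_Jy_J^3-p_1y_2^3+\sum_{j=2}^{J-1}p_j(y_j^3-y_{j+1}^3)
\]
(this is a discrete form of a computation in \cite{LV}). Here $|y_j^3-y_{j+1}^3|\le\frac12y_j^4+C\delta_j^2$ because $\delta_j$ is bounded. After integrating in $x$ we find that
\begin{equation}\label{2.7}
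\sum_{j\ge2}\int p_jy_j^4\,dx\le C .
\end{equation}

{\it Step 3.} Let $j(x)$ be the largest $j\ge1$ with $u(-j,x)\ge\theta_2$, or $j(x)\equiv1$ if there is none. Let $\omega_j(x)\equiv e^{-\beta\kappa(j-j(x))_+}$, with $\kappa$ from Lemma \ref{L.2.1}(ii) for $\theta_2$. Then $u(-j,x)^\beta\le C\omega_j(x)$. Choose $\eta\in(0,1)$ with $\rho\equiv e^{-\beta\kappa}(1-\eta)^{-1}<1$. Considering the cases $y_j\le\eta$ and $y_j>\eta$, we get
\[
p_j\omega_j\le\rho\,p_{j-1}\omega_{j-1}+\eta^{-4}p_jy_j^4\qquad\text{when } j>j(x).
\]
If $j\le j(x)$, then $j=1$ or $u(-j,x)\ge\theta_2$. So \eqref{2.4} and \eqref{2.7} show that $S_J\equiv\sum_{j=1}^J\int p_j\omega_j\,dx$ satisfies $S_J\le\rho S_J+C$. Hence $\sum_j\bbE u(Z_j)^\beta\le C$. Finally, $u(Z_\tau)\le Cu(Z_j)e^{C|X_\tau-X_j|}$ for $\tau\in[j,j+1]$, and the claim follows because the drift is bounded.
\end{proof}

We record two consequences. First, if $U\in\calE$, then \eqref{2.3} applied to $U^{-s}$ with $s\to\infty$ and Lemma \ref{L.2.1}(i) show that $U/u$ is bounded along $\bbP_z^u$-almost every path. Thus
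\begin{equation}\label{2.8}
U(Z_\tau)\to0\quad\text{and}\quad A_U<\infty\qquad\bbP_z^u\text{-a.s., for all }U\in\calE .
\end{equation}
Second, Lemma \ref{L.2.2} with $\beta=\gamma/2$ and the strong Markov property give
$\bbE_z^u\int_0^\infty(k_u\one_{\{u\le\eps\}})(Z_\tau)d\tau\le C\eps^{\gamma/2}$ for all $z$ and $\eps\le\frac12$. By Khasminskii's lemma (that is, by expanding the exponential and using the Markov property), there is $\eps_0>0$ independent of $u$ and $z$ such that
\begin{equation}\label{2.9}
\bbE^u_z\exp\Big(2\int_0^\infty(k_u\one_{\{u\le\eps_0\}})(Z_\tau)\,d\tau\Big)\le2 .
\end{equation}

We also need a way to compare generalized solutions. Below, $dM'_z/dM_z$ is the density of the absolutely continuous part of $M_z'$.

\begin{lemma}\label{L.2.3}
Let $M\neq0$ and $M'$ be generalized solutions, let $v=M[V]$ and $v'=M'[V']$ be finite, and assume that $A_V+A_{V'}<\infty$ $M$-a.e. Then
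\[
\lim_{\tau\to\infty}\frac{v'(Z_\tau)}{v(Z_\tau)}=\frac{dM'_z}{dM_z}\qquad M_z\text{-a.e.}
\]
In particular, $v\le v'$ implies $M\le M'$.
\end{lemma}

\begin{proof}
By \eqref{1.5}, the density on $\calF_\tau$ of the finite measure $e^{-A_{V'}}M'_z$ with respect to $e^{-A_V}M_z$ is $e^{\int_0^\tau(V-V')(Z_s)ds}v'(Z_\tau)/v(Z_\tau)$. By the martingale convergence theorem, it tends to $e^{A_V-A_{V'}}dM'_z/dM_z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.1}]
For non-zero $u\in\calE$, \eqref{2.8} lets us define
\[
M^u_z\equiv u(z)\,e^{A_u}\,\bbP^u_z ,
\]
and we let $M^0\equiv0$. The Markov property shows that $M^u$ is a generalized solution, and by \eqref{2.1} it is the only one satisfying \eqref{1.7}. Clearly $M^{u^s}_{(t,x)}=M^u_{(t+s,x)}$. Let $\calK'\equiv\{M^u\,|\,u\in\calE\}$. We prove (ii) for $\calK'$ and then show that $\calK'=\calK$.

{\it Order.} By \eqref{2.8}, Lemma \ref{L.2.3} applies to any pair $M^u,M^U$. So $u\le U$ implies $M^u\le M^U$. Conversely, if $M^u\le M^U$, then the supermartingale $\min\{U/u,1\}(Z_\tau)$ tends to 1 $\bbP^u_z$-a.s., whence $U(z)\ge u(z)$. In particular, $u\mapsto M^u$ is one-to-one. Lemmas \ref{L.2.1} and \ref{L.2.3} and \eqref{2.8} also give
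\begin{equation}\label{2.10}
ce^{\kappa s}M^u\le M^{u^s}\le Ce^{Cs}M^u\qquad\text{for }s\ge0 .
\end{equation}

{\it Minorants.} Let $0\ne M\le M^U$ be a generalized solution. Then $v\equiv M[k_U]\le U$ is a sub-solution of \eqref{1.1}. The solutions $u_n$ of \eqref{1.1} with $u_n(-n,\cdot)=v(-n,\cdot)$ therefore increase to some $u\in\calE$ with $v\le u\le U$. By the Feynman-Kac formula and \eqref{1.5},
\[
u_n(z)=\int\Phi_n\,dM_z,\qquad\Phi_n\equiv\exp\Big(-\int_0^{t+n}k_{u_n}(Z_\tau)d\tau-\int_{t+n}^\infty k_U(Z_\tau)d\tau\Big).
\]
Since $A_U<\infty$, we have $\Phi_n\to e^{-A_u}>0$ $M_z$-a.e., and Fatou's lemma gives $u\ge M[k_u]$.

For the opposite inequality fix $s>0$, and consider the paths along which $U^{-s}\ge u_n$ at some $\tau\le t+n$. By \eqref{2.3} for $u_n$ on this time interval, they contribute at most $U^{-s}(z)$ to $\int\Phi_ndM_z$. On all other paths $\Phi_n\le e^{-A_{U^{-s}}}$, which is $M_z$-integrable by \eqref{2.10}. Hence $u\le M[k_u]+U^{-s}$. Letting $s\to\infty$ yields \eqref{1.7}, so $M=M^u\in\calK'$.

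{\it Sums.} If $u,u'\in\calE$, then $\max\{u,u'\}$ is a sub-solution and, by \eqref{1.3}, $\min\{u+u',1\}$ is a super-solution. So there is $U\in\calE$ between them. By \eqref{2.10}, each non-negative linear combination of $M^u$ and $M^{u'}$ lies below some $M^{U^s}$, and hence belongs to $\calK'$. If $M^w=M^u+M^{u'}$, then $w\ge\max\{u,u'\}$, and so $w=M^u[k_w]+M^{u'}[k_w]\le u+u'$.

{\it Admissibility.} Given $u\in\calE$, let $V\equiv k_u\one_{\{u>\eps_0\}}$. Then $u\le M^u[V]\le2u$ by \eqref{2.9}, so $M^u\in\calK$ by Lemma \ref{L.2.2}.

Conversely, let $0\neq M\in\calK$, with $V$ and $v$ as in \eqref{1.6}. Since $\calK'$ is a cone, we may multiply $M$ by a constant and assume that $V=0$ on $\{v<1\}$. Then $\min\{v,1\}\not\equiv1$ is a super-solution of \eqref{1.1}. The solutions $u_n$ which equal it at the times $-n$ decrease to some $u\in\calE$ with $u\le v$, and
\[
u_n(z)=\int\exp\Big(-\int_0^{t+n}k_{u_n}(Z_\tau)d\tau-\int_{t+n}^\infty V(Z_\tau)d\tau\Big)\min\{1,v(Z_{t+n})^{-1}\}\,dM_z .
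\]
By \eqref{1.6} and $k_{u_n}\le Kv^\gamma$, the integrand tends to $e^{-A_u}>0$ a.e. Fatou's lemma gives $M[k_u]\le u=M^u[k_u]$. So $M\le M^u$ by Lemma \ref{L.2.3}, and $M\in\calK'$.
\end{proof}

\section{The Proofs of Theorems \ref{T.1.2} and \ref{T.1.3}}\label{S3}

From now on $d=1$. We will find a single space-time domain $\Omega$ which eventually contains the paths of all entire solutions. This turns $\calK$ into a cone of ordinary solutions of \eqref{1.4} in $\Omega$, whose extremal elements we then identify.

We use two classical facts. First, if two one-dimensional diffusions are driven by the same Brownian motion and have ordered initial values and ordered locally Lipschitz drifts, then they stay ordered. We refer to this as {\it coupling}. Second, the fundamental solution of $\partial_t-\partial_{xx}-V$ with a bounded $V$, on $\bbR$ or with Dirichlet conditions on a moving interval, satisfies
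\begin{equation}\label{3.1}
\det\big[\Gamma(t,x_j;s,y_i)\big]_{i,j\le m}\ge0\qquad\text{for } x_1\le\dots\le x_m,\quad y_1\le\dots\le y_m .
\end{equation}
Indeed, this determinant is the total weight of $m$ non-intersecting paths \cite{KM}. The case $m=2$ shows that if the difference of two solutions of \eqref{1.1} changes sign at most once, in a given direction, then the same is true at all later times.

Let $U^\pm\in\calE$ be any subsequential limits of the $w_n^\pm$ from Theorem \ref{T.1.2}(iii). Then for each $u\in\calE$,
\begin{equation}\label{3.2}
U^+(t,x)<u(t,x)\quad\Longrightarrow\quad U^+(t,\cdot)\le u(t,\cdot)\ \text{ on }(-\infty,x],
\end{equation}
and symmetrically for $U^-$ (this is the steepness property from \cite{N}). Define $t^\pm(x)$ by $U^\pm(t^\pm(x),x)=\frac12$, so that $t^\pm(0)=0$, and let
\[
T_0(x)\equiv\max\Big\{\frac{|x|}{2b},\ \sup_{0\le\pm y\le|x|}\big(-t^\pm(y)\big)\Big\}\qquad\text{for }\pm x\ge0 .
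\]
By Lemma \ref{L.2.1}, $T_0$ has uniformly bounded oscillation on unit intervals. Hence there is a smooth $T$ such that $xT'(x)>0$ for $x\neq0$ and $T-T_0$ is bounded. We take $T-T_0$ larger than a constant fixed in the next lemma, and define
\[
D(t,x)\equiv-t-T(x),\qquad\Omega\equiv\{D>0\},\qquad\calN\equiv\{u\in\calE\,|\,u(0,0)\le\tfrac15\}.
\]
The set $\calN$ is compact. The time slices of $\Omega$ are bounded intervals which increase to $\bbR$ as $t\to-\infty$.

\begin{lemma}\label{L.3.1}
(i) If $u\in\calN$, then $u\le\eps_0e^{-\kappa D}$ on $\Omega$, with $\kappa>0$ independent of $u$.

(ii) If $M\in\calK$ and $\beta>0$, then $D(Z_\tau)\to\infty$ and $\int_0^\infty e^{-\beta D(Z_\tau)}d\tau<\infty$ $M$-a.e.

(iii) For any $z$ and $\delta>0$ we have $\lim_{s\to\infty}\bbP^u_z(\inf_\tau D(Z_\tau)>-s)=1$, uniformly in $u\in\calN$ with $u(0,0)\ge\delta$.
\end{lemma}

\begin{proof}
(i) Assume that $x\ge0$, $t<-T_0(x)$, and $u(t,x)\ge\frac12$. Then $U^+(t,x)<u(t,x)$. By \eqref{3.2} and Lemma \ref{L.2.1}(iii), $u$ is at least the sub-solution $\frac12U^+$ on the parabolic boundary of $(t,0]\times(-\infty,x)$. So $u(0,0)\ge\frac14$, a contradiction. The case $x\le0$ is symmetric, so $u(t,x)<\frac12$ whenever $t<-T_0(x)$. Lemma \ref{L.2.1}(ii) now gives the claim, provided $T-T_0$ is large enough.

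(ii), (iii) Let $0\not\equiv u\in\calE$. By \eqref{2.3}, outside an event of $\bbP^u_z$-probability at most $Ce^{-cs}/u(z)$ we have $(U^\pm)^{-s}<u/2$ along the whole path (constants may now depend on $z$). Then Lemma \ref{L.2.1}(i) gives
\[
t^\pm(X_\tau)\ge t-\tau-s-C+c\,|\ln u(Z_\tau)|\qquad\text{for all }\tau .
\]
Each point between $X_0$ and $X_\tau$ is visited by time $\tau$, so
\[
D(Z_\tau)\ge\min\Big\{\inf_{\tau'\le\tau}\big(\tau-\tau'+c\,|\ln u(Z_{\tau'})|\big)-s,\ \ \tau-\frac{|X_\tau|}{2b}\Big\}-C .
\]
As the drift is bounded by $b$, the second entry is at least $\tau/4-\xi$, where $\xi$ is a finite random variable whose law does not depend on $u$. This proves (iii), and (ii) follows from Lemma \ref{L.2.2}.
\end{proof}

For $M\in\calK$ and $z\in\Omega$, let
\[
v_M(z)\equiv M_z(Z\text{ stays in }\Omega).
\]
If $u\in\calN$, then Lemma \ref{L.3.1}(i) and \eqref{2.9} give $v_{M^u}\le2u$. So each $v_M$ is bounded, by \eqref{2.10}. For an open set $O$, let
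\[
S_O^Rw(z)\equiv\bbW_x\big[e^{\int_0^Ra(X_s)ds}\,w(Z_R);\ Z\text{ stays in $O$ up to time }R\big].
\]
Then $v_M=S^R_\Omega v_M$ by \eqref{1.5}. Hence $v_M$ belongs to the set $\calD$ of non-negative solutions of \eqref{1.4} in $\Omega$ which vanish continuously on $\partial\Omega\cap\{x\ne0\}$. By Schauder estimates, these are $C^{1,2}$ up to that part of the boundary.

Let $\calC\equiv\{v_M\,|\,M\in\calK\}$, with locally uniform convergence. By \eqref{1.5}, $v_M$ determines the restriction of $M_z$ to the paths which stay in $\Omega$ after time $R$, and does so linearly and monotonically. These restrictions increase to $M_z$ by Lemma \ref{L.3.1}(ii). So $M\mapsto v_M$ is an isomorphism of the ordered cones $\calK$ and $\calC$. For $v=v_M\not\equiv0$, let $\bbQ_z^v$ be the normalized restriction of $M_z$ to the paths which stay in $\Omega$. It is the law of the diffusion with drift $2v_x/v$. Fix $z_0\equiv(-T(0)-1,0)$.

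\begin{lemma}\label{L.3.2}
If $w\in\calD$ and $w\le v\in\calC$, then $w\in\calC$. The set $\calC_1\equiv\{v\in\calC\,|\,v(z_0)=1\}$ is compact. There is $c_0>0$ such that $v_M(z_0)\le c_0$ implies $u_M\in\calN$.
\end{lemma}

\begin{proof}
If $w\le v_M$, then $(w/v_M)(Z_\tau)$ is a bounded martingale under each $\bbQ^{v_M}_z$. So it has a limit $\xi\in[0,1]$ $M$-a.e. Then $\xi M\le M$ is a generalized solution with $v_{\xi M}=w$, and $\xi M\in\calK$ by Theorem \ref{T.1.1}.

Next let $u\in\calN$ and $u(0,0)\ge\frac1{10}$. By Lemma \ref{L.3.1}(iii) and $M_z^u\ge u(z)\bbP^u_z$, there is $s>T(0)+2$, independent of $u$, with $M^u_{(0,0)}(\inf_\tau D(Z_\tau)>-s)\ge\frac1{20}$. Then \eqref{2.10} gives $v_{M^u}(-s,0)\ge c$, and the Harnack inequality gives $v_{M^u}(z_0)\ge c_0$ with a uniform $c_0>0$.

For any $0\ne M\in\calK$, the function $r\mapsto u_{rM}(0,0)$ increases from 0 to 1 by \eqref{2.10}, and it at most doubles when $r$ doubles. So it lies in $[\frac1{10},\frac15]$ for some $r$, and then $r\,v_M(z_0)\ge c_0$. This proves the last claim. It also shows that each $v\in\calC_1$ satisfies $v\le2u/c_0$ for some $u\in\calN$. Thus any sequence in $\calC_1$ has a subsequential limit $v\in\calD$ with the same property. By \eqref{2.9},
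\[
v=S_\Omega^Rv\le2c_0^{-1}S_\Omega^Ru\to2c_0^{-1}v_{M^u}\qquad\text{as }R\to\infty,
\]
so $v\in\calC$ by the first claim.
\end{proof}

The cone $\calC$ is a lattice in its own order, the greatest lower bound of $v$ and $v'$ being $\lim_RS^R_\Omega\min\{v,v'\}$. By the Choquet-Meyer theorem \cite{Ph}, each $v\in\calC$ is therefore the integral of a unique finite measure on the extreme points of $\calC_1$.

\begin{lemma}\label{L.3.3}
The map $v\mapsto v_x(z_0)$ is a homeomorphism from the extreme points of $\calC_1$ onto a compact set $\Sigma\subset\bbR$. Denote its inverse by $\sigma\mapsto v_\sigma=v_{M^\sigma}$.

(i) If $\sigma_1<\dots<\sigma_m$ and $x_1<\dots<x_m$, then $\det[v_{\sigma_i}(t,x_j)]\ge0$. Moreover, $(v_{\sigma_2}/v_{\sigma_1})_x>0$.

(ii) There is a continuous $\la:\Sigma\to[\la_0,\infty)$ with $M^\sigma_{(t,x)}=e^{\la(\sigma)t}M^\sigma_{(0,x)}$, and Theorem \ref{T.1.2}(i) holds with this $\Sigma$.
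\end{lemma}

\begin{proof}
(i) Let $Y_s\equiv X_{t-s}$ be the position of the path at the actual time $s$. A {\it tail event} is one which depends only on the germ of $Y$ at $-\infty$. If $v$ is extreme and $E$ is a tail event, then $z\mapsto v(z)\bbQ^v_z(E)$ is an element of $\calC$ below $v$, hence a multiple of $v$. By L\'evy's zero-one law, the multiple is 0 or 1.

Let $\Gamma$ be the Dirichlet fundamental solution of \eqref{1.4} in $\Omega$. The density of $\bbQ^v_z$ with respect to $\bbQ^v_{z_0}$ on the $\sigma$-algebra generated by $(Y_s)_{s\le-n}$ is $\Gamma(z;-n,Y_{-n})/[v(z)\Gamma(z_0;-n,Y_{-n})]$. This is a reverse martingale with mean 1, and tail events are trivial. So
\begin{equation}\label{3.3}
v(z)=\lim_{n\to\infty}\frac{\Gamma(z;-n,Y_{-n})}{\Gamma(z_0;-n,Y_{-n})}\qquad\bbQ^v_{z_0}\text{-a.s.}
\end{equation}
Given $m$ distinct extreme points, choose for each a path satisfying \eqref{3.3} on a countable dense set of $z$. Along a subsequence of $n$, these paths are in a fixed order. If we label the extreme points $v_1,\dots,v_m$ in this order, then \eqref{3.1} shows that all minors of $[v_i(t,x_j)]$ are non-negative.

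In particular, $\rho\equiv v_2/v_1$ has $\rho_x\ge0$. It solves
\begin{equation}\label{3.4}
\rho_t=\rho_{xx}+2(\ln v_1)_x\,\rho_x .
\end{equation}
If $\rho_x$ vanished somewhere, the strong maximum principle for $\rho_x$ would make $\rho$ constant at all earlier times, and so $v_1=v_2$. Thus $\rho_x>0$, and likewise for the other pairs. This proves (i) and injectivity of $v\mapsto v_x(z_0)$.

{\it Compactness.} Let $v_{\sigma_n}\to v=\int v_\sigma d\mu(\sigma)$, with $\sigma_n$ increasing (the decreasing case is symmetric). Then $v/v_{\sigma_n}$ is non-decreasing in $x$. Assume that $w\equiv\int_{\sigma<\sigma_n}v_\sigma d\mu\not\equiv0$. Since $w/v_{\sigma_n}$ is strictly decreasing in $x$, we can couple paths $X'\le X$ with laws $\bbQ^w_z$ and $\bbQ^{v_{\sigma_n}}_z$. Then
\[
(w/v_{\sigma_n})(Z'_\tau)\le(v/v_{\sigma_n})(Z'_\tau)\le(v/v_{\sigma_n})(Z_\tau).
\]
The right-hand side is a non-negative martingale, so it is a.s.\ bounded. The left-hand side is a multiple of the likelihood ratio of the two laws, so $\bbQ_z^w\ll\bbQ_z^{v_{\sigma_n}}$. The density is tail-measurable and hence constant. This makes $w$ a multiple of $v_{\sigma_n}$, a contradiction. So the probability measure $\mu$ is carried by $[\lim\sigma_n,\infty)$. Its mean is $v_x(z_0)=\lim\sigma_n$, so it is a Dirac mass and $v$ is extreme.

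(ii) A backward time shift of $M^\sigma$ lies below $M^\sigma$ and is thus a multiple of it. This yields $\la=\la(\sigma)$. We have
\begin{equation}\label{3.5}
e^{-\la t}v_\sigma(t,x)=M^\sigma_{(0,x)}\big(\tau-T(X_\tau)>t\text{ for all }\tau\big),
\end{equation}
which is non-increasing in $t$. So $\calL v_\sigma(t,\cdot)\le\la v_\sigma(t,\cdot)$ on intervals exhausting $\bbR$, and therefore $\la\ge\la_0$. We now know that $\mu\mapsto u_\mu$ is an order-preserving bijection with an order-preserving inverse, and that \eqref{1.9} holds. Also, $\mu\mapsto\int v_\sigma d\mu$ is a homeomorphism onto $\calC$ because $\Sigma$ is compact.

We claim that $u\mapsto v_{M^u}(z)$ is continuous on $\calN$ for each $z\in\Omega$. This is true for $u\mapsto S^R_\Omega u(z)$, so it suffices to show that $S^R_\Omega u(z)\to v_{M^u}(z)$ uniformly on $\calN$. Both sides are at most $2u(z)$, so we may assume $u(0,0)\ge\delta$. Now
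\[
S^R_\Omega u(z)=u(z)\,\bbE^u_z\big[e^{\int_0^Rk_u(Z_\tau)d\tau};\ Z\text{ stays in $\Omega$ up to time }R\big],
\]
and the integrands are bounded in $L^2$ by \eqref{2.9}. By Lemma \ref{L.3.1}(i), it is enough to show for each $\eta>0$ that $\bbP_z^u(E_R)\to0$ uniformly, where
\[
E_R\equiv\Big\{X\ \Big|\ \inf_{\tau\ge R}D(t-\tau,X_\tau)\le0\ \text{ or }\int_R^\infty e^{-\gamma\kappa D(t-\tau,X_\tau)}d\tau>\eta\Big\}.
\]
By Lemma \ref{L.3.1}(iii), we may restrict to the event $\{\inf_\tau D(Z_\tau)>-s\}$ with a fixed large $s$. On this event, \eqref{2.10} gives $\bbP_z^u\le C_{s,\delta}\bbQ^{v}_{(t-s,x)}$ with $v=v_{M^u}$. By (i), a path with the latter law can be coupled between the paths for $v_{\min\Sigma}$ and $v_{\max\Sigma}$. Since $T$ is monotone on each half-line, $D$ along it is at least the minimum of $D$ along these two. Lemma \ref{L.3.1}(ii) for these two fixed solutions proves the claim.

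So $u_\mu\mapsto\mu$ is a homeomorphism from the compact set $\calN$ onto its image, which contains all $\mu$ with mass at most $c_0$. Since $u_{c_0\delta_\sigma}(\cdot-1,\cdot)$ corresponds to $c_0e^{-\la(\sigma)}\delta_\sigma$, the function $\la$ is continuous. Finally, \eqref{1.9} and $\la\ge\la_0>0$ extend the homeomorphism from $\calN$ to $\calE$.
\end{proof}

It remains to identify $\Sigma$ with the set in Theorem \ref{T.1.2}. Fix $\sigma$, let $\la=\la(\sigma)$, and let $O$ be either $\Omega$ or $\Omega^+\equiv\Omega\cap\{x>0\}$. Put
\[
v(z)\equiv M_z^\sigma(Z\text{ stays in }O)\qquad\text{and}\qquad g\equiv\la v-v_t .
\]
As in \eqref{3.5}, $g\ge0$, and $g$ solves \eqref{1.4} in $O$. So $S_O^Rg$ decreases to a solution $g_\infty\ge0$ as $R\to\infty$. We claim that
\begin{equation}\label{3.6}
g_\infty=0 .
\end{equation}
Indeed, let $O_s\equiv O+(s,0)$ and $v^{(s)}(t,x)\equiv M^\sigma_{(t,x)}(Z\text{ stays in }O_s)=e^{\la s}v(t-s,x)$. Then $\partial_sv^{(s)}(t,x)=e^{\la s}g(t-s,x)$ in $O_s$, so for $(t,x)\in O$,
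\[
\int_0^1e^{\la s}g_\infty(t-s,x)\,ds\le\int_0^1S^R_{O_s}\partial_sv^{(s)}(t,x)\,ds\le S_{O_1}^R\big(v^{(1)}-v^{(0)}\big)(t,x).
\]
The right-hand side is the $M^\sigma_{(t,x)}$-measure of the paths which stay in $O_1$ and are outside $O$ at some time $\tau\ge R$. It is finite, and tends to 0 by Lemma \ref{L.3.1}(ii). This proves \eqref{3.6}.

Thus $g$ is the Poisson integral of its values on $\partial O$. Moreover, if $v\not\equiv 0$, then $(g/v)(Z_\tau)$ is a supermartingale for the diffusion with drift $2v_x/v$, and its mean tends to 0. Hence
\begin{equation}\label{3.7}
(g/v)(Z_\tau)\to0\qquad\text{a.s.\ for this diffusion.}
\end{equation}

\begin{lemma}\label{L.3.4}
The function $\la$ is convex on $\Sigma$ and takes each value at most twice.
\end{lemma}

\begin{proof}
Let $\sigma_1<\sigma_2<\sigma_3$, let $\bv$ be the column vector with entries $v_{\sigma_i}$, and let $\Lambda$ be the diagonal matrix with entries $\la(\sigma_i)$. Put $\bg\equiv\Lambda\bv-\bv_t$. At a point $(s,y)\in\partial\Omega$ with $y\neq0$ we have
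\[
\bg(s,y)=-\frac{\bv_x(s,y)}{T'(y)}=\frac1{|T'(y)|}\lim_{y'\to y}\frac{\bv(s,y')}{|y'-y|},
\]
with the limit taken from inside $\Omega$. Lemma \ref{L.3.3}(i) therefore gives
\[
\det[\bv(s,y_1),\bv(s,y_2),\bg(s,y)]\ge0\qquad\text{for }y_1<y_2 .
\]
This holds at {\it both} ends of the time slice, because a cyclic permutation of three columns is even. For $t>s$ and $x<x'$, the Cauchy-Binet formula and \eqref{3.1} now yield $\det[\bv(t,x),\bv(t,x'),\bg(s,y)]\ge0$. By \eqref{3.6}, $\bg(t,x)$ is an integral of such vectors $\bg(s,y)$ against a non-negative measure, so we may put it in the last column. After dividing by $x'-x$ and letting $x'\to x$, we obtain $\det[\bv,\bv_x,\bg]\ge0$. That is,
\begin{equation}\label{3.8}
\det[\bv,\bv_x,\Lambda\bv]\ge\det[\bv,\bv_x,\bv_t]=\det[\bv,\bv_x,\bv_{xx}]\ge0\qquad\text{in }\Omega,
\end{equation}
the last inequality again by Lemma \ref{L.3.3}(i). At $z_0$, the rows of the first matrix are $(1,\sigma_i,\la(\sigma_i))$. This proves convexity.

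If the three values $\la(\sigma_i)$ are equal, then the Wronskian in \eqref{3.8} vanishes identically. Let $\rho_i\equiv v_{\sigma_i}/v_{\sigma_1}$. Since $(\rho_2)_x>0$, we get $\rho_3=c_1(t)+c_2(t)\rho_2$. Both ratios solve \eqref{3.4}, so $c_1'+c_2'\rho_2=0$ and $c_1,c_2$ are constant. The $v_{\sigma_i}$ are then linearly dependent, contradicting uniqueness of the representing measures.
\end{proof}

Let $\Sigma_0\equiv\{\sigma\,|\,\la(\sigma)=\la_0\}$, and let $\Sigma_\pm$ be the set of $\sigma\notin\Sigma_0$ for which $X_\tau\to\pm\infty$ $M^\sigma$-a.e. Let $\tau_n$ be the hitting time of $n$ by $X$, and put
\[
m_n(\la)\equiv\partial_\la\ln\phi_\la^+(n),\qquad H_n(\la)\equiv\ln\phi^+_\la(n)-\la\,m_n(\la).
\]
The properties of these quantities that we need are collected in Lemma \ref{L.A.1} in the Appendix.

\begin{lemma}\label{L.3.5}
We have $\Sigma=\Sigma_-\cup\Sigma_0\cup\Sigma_+$. If $\sigma\in\Sigma_+$, then $\la(\sigma)\le\la_*^+$ and
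\begin{equation}\label{3.9}
\tau_n\le m_n(\la')+o(n)\quad M^\sigma\text{-a.e.},\qquad\text{for each }\la'\in(\la_0,\la(\sigma)).
\end{equation}
\end{lemma}

\begin{proof}
Assume that $\la\equiv\la(\sigma)>\la_0$ and $\sigma\notin\Sigma_-\cup\Sigma_+$, and let $v\equiv v_\sigma$. Tail events are trivial, and $M_z^\sigma$ is equivalent to the law of a diffusion with bounded drift. So a.e.\ path visits 0 at arbitrarily large times, and $S^R_{\Omega^+}v\to0$ as $R\to\infty$.

Let $\calL\chi=\la_0\chi$ with $\chi(0)=0$ and $\chi'(0)=1$, so that $\chi>0$ on $(0,\infty)$. We first show that $v(t,\cdot)/\chi$ is non-increasing for $x>0$. If $\psi\ge0$ and $\psi/\chi$ is non-increasing in $x$, then so is
\[
\frac{S^\tau_{\Omega^+}\psi(t,x)}{\chi(x)}=e^{\la_0\tau}\,\bbE_x\Big[\frac\psi\chi(Z_\tau);\ D(Z_s)>0\text{ for }s\le\tau\Big].
\]
Here $X$ is the diffusion on $(0,\infty)$ with drift $2\chi'/\chi$, and we have used coupling and $D_x<0$. Now let $\eta(x)\equiv1-(1-x/\eps)_+^2$. Then
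\[
\psi\equiv(\partial_t-\calL)(\eta v)=2\eps^{-2}\,[v-2(\eps-x)v_x]\,\one_{\{x<\eps\}}
\]
has the above property at all times in $[t-R,t]$ when $\eps$ is small. By Duhamel's formula, so does $\eta v-S^R_{\Omega^+}(\eta v)$ at time $t$. We obtain the claim by letting $\eps\to0$ and then $R\to\infty$.

By \eqref{3.7} there are $t_n\to-\infty$ with $(g/v)(t_n,0)\to0$. By the Harnack inequality for $v$ and $g$, a subsequence of $v(t_n+t,x)/v(t_n,0)$ converges for $t<0$ to $e^{\la t}\phi(x)$, where $\phi\ge0$ and $\calL\phi=\la\phi$. Moreover, $\phi(0)\ge1$ by \eqref{3.5}. So $\phi\ge c\phi_\la^+$ or $\phi\ge c\phi^-_\la$, and by reflection we may assume the former. Since $\phi/\chi$ is non-increasing on $(0,\infty)$,
\[
(\la-\la_0)\int_0^x\chi\phi\,dy=(\chi\phi'-\chi'\phi)(x)+\phi(0)\le\phi(0).
\]
But $\chi\ge c\phi_\la^-$ on $[1,\infty)$ by the reflected form of \eqref{A.2}, because $\chi$ is a positive super-solution of $\calL-\la$. Also $\phi^+_\la\phi^-_\la\ge c$ by Lemma \ref{L.A.1}. So the integral diverges, a contradiction. This proves the first claim.

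Now let $\sigma\in\Sigma_+$, and define $v$ and $g$ with $O=\Omega^+$. Then $v>0$. For $s>0$, the ratio $e^{-\la s}v(t+s,x)/v(t,x)$ is the probability that the diffusion with drift $2v_x/v$, started from $(t,x)$, satisfies $D>s$ forever. It is non-increasing in $x$ by coupling, so $g/v$ is non-decreasing in $x$. By \eqref{3.7}, a.s.\ for all large $\tau$ we have $\calL v\ge\la'v$ on $\{t-\tau\}\times(0,X_\tau]$. With $\phi\equiv\phi^+_{\la'}$, the Wronskian $\phi v_x-\phi'v$ is non-decreasing on this interval and non-negative at 0. Hence the drift of $X$ is eventually at least $2(\phi'/\phi)(X_\tau)$. Coupling from a large time on and Lemma \ref{L.A.1} give the inequality in \eqref{3.9} a.s. It is a tail event, so it holds $M^\sigma$-a.e.

On the other hand, $v_\sigma$ is bounded, so \eqref{A.2} gives
\[
\bbQ^{v_\sigma}_{z_0}(\tau_n\le s)\le C\,\bbW_0\big[e^{\int_0^{\tau_n}a(X_\tau)d\tau};\ \tau_n\le s\big]\le\frac{Ce^{\la's}}{\phi^+_{\la'}(n)} .
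\]
Together with \eqref{3.9}, this shows that $\limsup_nH_n(\la')/n\le0$ for all $\la'\in(\la_0,\la(\sigma))$. By \eqref{A.3} these inequalities are strict, so $\la(\sigma)\le\la_*^+$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.2}]
(i), (ii) Let $\la\in(\la_0,\la_*^+)$, and let $M$ have mass $v=e^{\la t}\phi_\la^+(x)$. By Lemma \ref{L.A.1}, there is $\delta>0$ with $H_n(\la)\le-2\delta n$ for large $n$, and a.e.\ path has $X_\tau\to\infty$ and $\tau_n=m_n(\la)+o(n)$. So for large $n$,
\[
v(Z_\tau)\le e^{-\delta n-\la(\tau-\tau_n)}\qquad\text{whenever }X_\tau\in[n,n+1].
\]
Hence $M$ is admissible, with $V=0$. By \eqref{1.9}, its measure is carried by the at most two points $\sigma$ with $\la(\sigma)=\la$. For any atom $\sigma$ we have $|M^\sigma|=e^{\la t}\phi(x)$ with $\phi\le C\phi_\la^+$, so $\phi$ is a multiple of $\phi^+_\la$. Thus $M$ is a multiple of $M^{\sigma(\la)}$ for some $\sigma(\la)\in\Sigma_+$. In particular, $\la_*^+\le\max_\Sigma\la<\infty$.

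Let $\sigma\in\Sigma_+$ and $\la_0<\la''<\la(\sigma)$. By \eqref{3.9} and \eqref{A.3}, the paths of $M^\sigma$ reach large $n$ earlier than those of $M^{\sigma(\la'')}$. So coupling forces $\sigma>\sigma(\la'')$. Convexity of $\la$ then shows that each $\sigma'>\sigma$ has $\la(\sigma')>\la(\sigma)$, and $\sigma'\in\Sigma_+$ by coupling. So $\Sigma_+$ lies to the right of the rest of $\Sigma$, and $\la$ is strictly increasing on it.

By Lemma \ref{L.3.5} and compactness of $\Sigma$, $\la$ therefore maps $\Sigma_+$ onto $(\la_0,\la_*^+]$, and $\inf\Sigma_+=\max\Sigma_0$ if $\Sigma_+\neq\emptyset$. The symmetric statements hold for $\Sigma_-$. Since $\Sigma\ne\emptyset$, the set $\Sigma_0$ is never empty, and it has at most two points by Lemma \ref{L.3.4}. Thus $\la$ maps $\{\max\Sigma_0\}\cup\Sigma_+$ and $\{\min\Sigma_0\}\cup\Sigma_-$ homeomorphically onto $[\la_0,\la_*^+]$ and $[\la_0,\la_*^-]$, and these two sets cover $\Sigma$. With Lemma \ref{L.3.3}, this proves (i) and the first claim in (ii).

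Assume now that $\min\{\la_*^-,\la_*^+\}>\la_0$, and fix $\sigma_\pm\in\Sigma_\pm$ with finite masses. By \eqref{3.5}, $e^{\la(\sigma)n}v_\sigma(-n,x)$ increases to $|M^\sigma|(0,x)$. The ratio of its $(n-1)$-st and $n$-th terms is $1-\pi_n(\sigma)$, where
\[
\pi_n(\sigma)\equiv\bbQ^{v_\sigma}_{(-n,x)}\big(\inf_\tau D(Z_\tau)\le1\big).
\]
So $\sum_n\pi_n(\sigma_\pm)<\infty$. For $\sigma_-\le\sigma\le\sigma_+$, coupling gives $\pi_n(\sigma)\le\pi_n(\sigma_-)+\pi_n(\sigma_+)$. Hence $|M^\sigma|(0,x)$ is finite and continuous in such $\sigma$. The rest of (ii) follows by letting $\la\downarrow\la_0$.

(iii) Let $U^+=u_\mu$ and $\sigma^*\equiv\max\Sigma$, and assume that $M\equiv\int_{\sigma<\sigma^*}M^\sigma d\mu\ne0$. The density $dM_z/dM_z^{\sigma^*}$ is tail-measurable by Lemma \ref{L.2.3}, so it equals a constant $r$. Then $rM^{\sigma^*}\le M$ forces $r=0$, so $M$ and $M^{\sigma^*}$ are mutually singular.

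Let $u\equiv u_{r'\delta_{\sigma^*}}$ with $r'>\mu(\{\sigma^*\})$. By Lemma \ref{L.2.3}, eventually $U^+<u$ along the paths of $M^{\sigma^*}$, and $U^+>u$ along those of $M$. The latter can be coupled to the left of the former, which contradicts \eqref{3.2}. So $\mu$ is a multiple of $\delta_{\sigma^*}$, and the multiple is determined by $U^+(0,0)=\frac12$. Since $U^+$ was any subsequential limit, the whole sequence converges. The same argument applies to $U^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1.3}]
By \eqref{1.2} and \eqref{1.3}, we have $f(x,u)\ge a(x)u\psi(u)$ for some non-increasing $\psi\in C^1((0,1])$ which is positive on $[0,1)$, vanishes at 1, and equals $1-Cu^\gamma$ near 0. So the hypotheses of \cite[Theorem 1.1]{Z} hold. That theorem gives, for each $\la'\in(\la_0,2a_-)$, a right-moving transition front $u'\le e^{\la't}\phi_{\la'}^-(x)$.

By Lemma \ref{L.2.3}, $M^{u'}$ lies below the generalized solution with mass $e^{\la't}\phi^-_{\la'}(x)$. Comparing the masses as $t\to\pm\infty$ shows that the measure of $u'$ is carried by $\{\la(\sigma)=\la'\}$. Since the paths tend to $-\infty$, it is a multiple of $\delta_{(\la',-)}$. Hence $\la_*^-\ge2a_-$, and $\la_*^+\ge2a_-$ by reflection.

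Now let $\la\in(\la_0,\la_*^-]$ and $u\equiv u_{\delta_{(\la,-)}}$. Take $\la'<\la$ as above, and let $w$ be any time shift of $u'$. Choose $U\in\calE$ above $u$ and $w$, and let $v\equiv M^u[k_U]$ and $v'\equiv M^w[k_U]$. These solve the same linear equation, and tail events are trivial for $\bbP_z^v$ and $\bbP_z^{v'}$ by \eqref{2.1}. So \eqref{3.3} holds for both, up to normalization, with the fundamental solution of that equation on $\bbR$. By \eqref{3.1}, $v/v'$ is then monotone in $x$, in the same direction for all $t$. The paths of $M^u$ reach $-n$ earlier than those of $M^w$, so coupling shows that $v/v'$ is non-increasing.

The proof of Theorem \ref{T.1.1} shows that $u$ and $w$ are the limits of the solutions of \eqref{1.1} with data $v(-n,\cdot)$ and $v'(-n,\cdot)$. So $u(t,\cdot)-w(t,\cdot)$ can only change sign from positive to negative.

Given $(t,x)$ with $u(t,x)\in[\eps,1-\eps]$, choose first the shift with $w(t,x)=\eps/2$. Then $u(t,\cdot)\ge w(t,\cdot)$ on $(-\infty,x]$. For the shift with $w(t,x)=1-\eps/2$, we get $u(t,\cdot)\le w(t,\cdot)$ on $[x,\infty)$. Since $u'$ is a transition front, so is $u$.
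\end{proof}

\appendix
\section*{Appendix}
\renewcommand{\theequation}{A.\arabic{equation}}
\renewcommand{\thetheorem}{A.\arabic{theorem}}
\setcounter{theorem}{0}
\setcounter{equation}{0}

\begin{proof}[Proof of Lemma \ref{L.2.1}]
(i) By the parabolic Harnack inequality and interior estimates, it suffices to prove $u(t-1,x)\ge cu(t,x)$. Since $0\le f\le a_+u$,
\[
G_s*u(t-s,\cdot)\le u(t,\cdot)\le e^{a_+s}G_s*u(t-s,\cdot).
\]
If $0\le\psi\le1$, the Cauchy-Schwarz inequality gives $G_s*\psi(y)\le e^{|x-y|^2/4s}(G_s*\psi(x))^{1/2}$. Also $G_s\le2^{d/2}G_{2s}$. After optimizing in $s$ in the first case, we obtain
\begin{equation}\label{A.1}
u(t,y)\le e^{\sqrt{a_+}|x-y|}\,u(t,x)^{1/2}\qquad\text{and}\qquad u(t-s,x)\le2^{d/2}e^{a_+s}u(t,x).
\end{equation}
Take $(t,x)=(0,0)$ and write $u(0,0)=e^{-N}$. The first bound gives $u(0,0)\le Cu(-1,0)^{1/2}$, so we may assume that $N$ is large.

Let $r\equiv N/(8\sqrt{a_+})$ and $n\equiv\lfloor\delta N\rfloor$. Here $\delta\le1/(4a_+)$ is fixed so small that Brownian motion leaves the ball $B_r(0)$ before time $n$ with probability at most $Ce^{-2N}$. By \eqref{A.1}, $u\le Ce^{-N/4}$ on $[-n,0]\times B_r(0)$. With $\psi\equiv u(-n,\cdot)$, the Feynman-Kac formula therefore gives
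\[
e^{n\calL}\psi(0)\ge e^{-N}\qquad\text{and}\qquad u(-1,0)\ge\tfrac12e^{(n-1)\calL}\psi(0)-Ce^{-7N/4}.
\]
It remains to show that $e^{(n-1)\calL}\psi(0)\ge ce^{-N}$. The kernel of $e^{s\calL}$ is
\[
P_s(x,y)=G_s(x-y)\,\bbE\exp\Big(s\int_0^1a\big(x+\tau(y-x)+\sqrt{2s}\,\xi_\tau\big)d\tau\Big),
\]
with $\xi$ a standard Brownian bridge. As $a$ is bounded and Lipschitz, it follows that
\[
P_{1-1/n}(x,y)\ge e^{-C(1+|x-y|^2)/n}P_1(x,y).
\]
Write $e^{n\calL}\psi(0)$ as an integral of $\psi(x_n)\prod_{j=1}^nP_1(x_{j-1},x_j)$, with $x_0=0$. The region where $\sum|x_j-x_{j-1}|^2>Ln$ contributes at most $(e^{a_+}2^{d/2}e^{-L/8})^n$, which is below $\frac12e^{-N}$ for a large constant $L$. On the remaining region, replacing each $P_1$ by $P_{1-1/n}$ costs at most a factor $e^{C(1+L)}$. This proves (i).

(ii) Fix $\theta'\in(\theta,1)$ and $\kappa>0$ with $f(x,u)\ge2\kappa u$ for $u\le\theta'$. Let $\psi$ be the principal Dirichlet eigenfunction of $-\Delta$ on the ball centered at $x$ with eigenvalue $\kappa$, normalized by $\psi(x)=\max\psi=1$. Then $\min\{\delta e^{\kappa s},\theta'\}\psi$ is a sub-solution for each $\delta>0$. By (i), it follows that $u(t,x)\ge\min\{ce^{\kappa s}u(t-s,x),\theta'\}$, which gives (ii).

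(iii) Fix $s>0$ and let $m\equiv\inf u^s/u$, which is positive by (i). Assume that $m<1$. Since $f(x,mu)\ge mf(x,u)$, the function $w\equiv u^s-mu\ge0$ satisfies $w_t\ge\Delta w-Cw$. Let $z_n$ be a minimizing sequence for $u^s/u$. By (i), a subsequence of $u(z_n+\cdot)/u(z_n)$ converges locally uniformly to some $\tilde u$. Then $\tilde u^s-m\tilde u$ is a non-negative super-solution which vanishes at the origin, and hence for all $t\le0$. So $\tilde u(-js,0)=m^{-j}\to\infty$. But (ii) and $u\le1$ show that $\tilde u(t,0)\le C$ for $t\le0$, a contradiction. Thus $u^s\ge u$. The inequality is strict by the strong maximum principle and $u(-\infty,x)=0$.
\end{proof}

\begin{lemma}\label{L.A.1}
Let $d=1$ and $\la>\la_0$. Then $\inf\phi^+_\la\phi^-_\la>0$, and
\begin{equation}\label{A.2}
\bbW_x\big[e^{\int_0^{\tau_y}(a(X_\tau)-\la)d\tau}\big]=\phi_\la^+(x)/\phi^+_\la(y)\qquad\text{for }x<y .
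\end{equation}
The diffusion with drift $2(\ln\phi_\la^+)'$ a.s.\ tends to $+\infty$ and satisfies $\tau_n=m_n(\la)+o(n)$. For each $\la'\in(\la_0,\la)$ there is $c>0$ such that
\begin{equation}\label{A.3}
m_n(\la')-m_n(\la)\ge cn\qquad\text{and}\qquad H_n(\la)-H_n(\la')\ge cn .
\end{equation}
The upper limit in \eqref{1.8} may be taken along integers.
\end{lemma}

\begin{proof}
The functions $(\ln\phi_\la^\pm)'$ are bounded by the Harnack inequality, and the Wronskian of $\phi_\la^\pm$ is a non-zero constant. This gives the first claim. The left-hand side of \eqref{A.2} is the smallest positive solution of $\calL\phi=\la\phi$ on $(-\infty,y]$ with $\phi(y)=1$. So it vanishes at $-\infty$ and equals the right-hand side. The diffusion has the scale function $-\phi_\la^-/\phi_\la^+$, so it tends to $+\infty$.

Start it from 0. The times $\tau_{n+1}-\tau_n$ are independent, and \eqref{A.2} gives
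\[
\bbE\,e^{-\delta(\tau_y-\tau_x)}=\frac{\phi^+_{\la+\delta}(x)\,\phi^+_\la(y)}{\phi^+_{\la+\delta}(y)\,\phi^+_\la(x)}\qquad\text{for }0\le x<y\text{ and }\delta>\la_0-\la .
\]
So these times have uniformly bounded exponential moments, $\bbE\tau_x=\partial_\la\ln\phi^+_\la(x)$, and $\operatorname{Var}\tau_n=-m_n'(\la)$. This yields the law of large numbers (from any starting point) and the last claim. Since the drift is bounded, each of the events $\tau_{n+1}-\tau_n\le1$ and $\tau_{n+1}-\tau_n\ge2$ has probability at least $c$, locally uniformly in $\la$. Hence $-m_n'(\la)\ge cn$ and $H_n'(\la)=-\la m_n'(\la)\ge cn$, which proves \eqref{A.3}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AM} G.~Alsmeyer and B.~Mallein, {\it A simple method to find all solutions to the functional equation of the smoothing transform}, J. Theoret. Probab. {\bf 35} (2022).

\bibitem{BH} H.~Berestycki and F.~Hamel, {\it Generalized transition waves and their properties}, Comm. Pure Appl. Math. {\bf 65} (2012).

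\bibitem{BGKM} J.~Berestycki, C.~Graham, Y.~H.~Kim, and B.~Mallein, {\it KPP traveling waves in the half-space}, arXiv:2305.17057.

\bibitem{CDS} J.~\v Cern\'y, A.~Drewitz, and L.~Schmitz, {\it (Un-)bounded transition fronts for the parabolic Anderson model and the randomized F-KPP equation}, Ann. Appl. Probab. {\bf 33} (2023).

\bibitem{F} R.~A.~Fisher, {\it The wave of advance of advantageous genes}, Ann. Eugenics {\bf 7} (1937).

\bibitem{GWZ} H.~Guo, K.~Wang, and M.~Zhou, {\it The Hamel-Nadirashvili conjecture for the Fisher-KPP equation}, arXiv:2610.27896.

\bibitem{HN1} F.~Hamel and N.~Nadirashvili, {\it Entire solutions of the KPP equation}, Comm. Pure Appl. Math. {\bf 52} (1999).

\bibitem{HN2} F.~Hamel and N.~Nadirashvili, {\it Travelling fronts and entire solutions of the Fisher-KPP equation in $\bbR^N$}, Arch. Ration. Mech. Anal. {\bf 157} (2001).

\bibitem{HR} F.~Hamel and L.~Roques, {\it Uniqueness and stability properties of monostable pulsating fronts}, J. Eur. Math. Soc. {\bf 13} (2011).

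\bibitem{KM} S.~Karlin and J.~McGregor, {\it Coincidence probabilities}, Pacific J. Math. {\bf 9} (1959).

\bibitem{KPP} A.~N.~Kolmogorov, I.~G.~Petrovskii, and N.~S.~Piskunov, {\it \'Etude de l'\'equation de la diffusion avec croissance de la quantit\'e de mati\`ere et son application \`a un probl\`eme biologique}, Bull. Univ. \'Etat Moscou S\'er. A {\bf 1} (1937).

\bibitem{KT} A.~Kor\'anyi and J.~C.~Taylor, {\it Minimal solutions of the heat equation and uniqueness of the positive Cauchy problem on homogeneous spaces}, Proc. Amer. Math. Soc. {\bf 94} (1985).

\bibitem{Ky} A.~E.~Kyprianou, {\it Travelling wave solutions to the K-P-P equation: alternatives to Simon Harris' probabilistic analysis}, Ann. Inst. H. Poincar\'e Probab. Statist. {\bf 40} (2004).

\bibitem{LXZZ} X.~Liang, L.~Xu, Q.~Zhou, and T.~Zhou, {\it An upper bound for the mean speed of transition fronts and unbounded front widths for Fisher-KPP equations in almost periodic media}, arXiv:2609.30760.

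\bibitem{LV} P.-L.~Lions and C.~Villani, {\it R\'egularit\'e optimale de racines carr\'ees}, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 321} (1995).

\bibitem{N} G.~Nadin, {\it Critical travelling waves for general heterogeneous one-dimensional reaction-diffusion equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 32} (2015).

\bibitem{NR} G.~Nadin and L.~Rossi, {\it Generalized transition fronts for one-dimensional almost periodic Fisher-KPP equations}, Arch. Ration. Mech. Anal. {\bf 223} (2017).

\bibitem{NRY} J.~Najnudel, B.~Roynette, and M.~Yor, {\it A Global View of Brownian Penalisations}, MSJ Memoirs {\bf 19}, 2009.

\bibitem{NRRZ} J.~Nolen, J.-M.~Roquejoffre, L.~Ryzhik, and A.~Zlato\v s, {\it Existence and non-existence of Fisher-KPP transition fronts}, Arch. Ration. Mech. Anal. {\bf 203} (2012).

\bibitem{Ph} R.~R.~Phelps, {\it Lectures on Choquet's Theorem}, 2nd ed., Lecture Notes in Math. {\bf 1757}, Springer, 2001.

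\bibitem{Pi} Y.~Pinchover, {\it Representation theorems for positive solutions of parabolic equations}, Proc. Amer. Math. Soc. {\bf 104} (1988).

\bibitem{Z} A.~Zlato\v s, {\it Transition fronts in inhomogeneous Fisher-KPP reaction-diffusion equations}, J. Math. Pures Appl. {\bf 98} (2012); arXiv:1103.3094.

\end{thebibliography}

\end{document}
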